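\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\hX}{\widehat X}
\newcommand{\hxi}{\widehat\xi}

\title{Edge universality of covariance and correlation matrices\\ without independence}
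\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $M\times N$ data matrix, with $N/M$ bounded away from $0$, $1$ and $\infty$. Suppose that its entries have a joint density which is uniformly log-concave and has a bounded logarithmic Hessian on the natural scale. Suppose also that the law of $X$ is preserved by changing the sign of any row or column, and by a group of permutations that is transitive on the rows and on the columns. We prove that the extreme eigenvalues of the covariance matrix and of the correlation matrix converge, at both edges, to the Tracy--Widom law. No part of $X$ is assumed to be independent of any other. The dependence need not be weak or decay, and the limiting spectrum need not be Marcenko--Pastur. Nothing is assumed about the spectrum or the eigenvectors: the square root edge and the absence of outliers are conclusions. The key step is a fourth moment bound for sign-equivariant Wiener chaos, which excludes outliers for every equivariant Lipschitz matrix function of the data. An entropy inequality converts this into control of the force acting on the edge eigenvalues.
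\end{abstract}

\section{Introduction}

We prove edge universality for covariance and correlation matrices built from data with no independent parts. The data matrix $X$ is a real $M\times N$ matrix. Put $n=\min\{M,N\}$ and $m=\max\{M,N\}$. For a fixed $\theta>0$ we work in the regime
\begin{equation}\label{dim}
\theta\le n/m\le 1-\theta,\qquad n\to\infty.
\end{equation}
The entries have a joint density proportional to $e^{-nV(X)}$. Here $V=V_N$ is any $C^2$ function such that, for fixed $0<a\le L$,
\begin{equation}\label{hess}
a\tr Y^TY\le \nabla^2V(X)[Y,Y]\le L\tr Y^TY\qquad\text{for all }X,Y\in\R^{M\times N}.
\end{equation}
The ratio $L/a$ may be arbitrarily large. In place of independent and identically distributed entries we assume the symmetry
\begin{equation}\label{sym}
V(AXB^T)=V(X),\qquad (A,B)\in\Gamma.
\end{equation}
The group $\Gamma$ contains all pairs of diagonal matrices with entries $\pm1$. It also contains a group of pairs of permutation matrices which acts transitively on the rows and on the columns. Exchangeable rows and columns suffice for the latter, and so does invariance under cyclic shifts.

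By (\ref{sym}), the columns $X_\alpha$ all have the same mean square norm, and by (\ref{hess}) it is of order one. After multiplying $X$ by a constant we assume that it equals $1$. The covariance matrix and the correlation matrix are
\[
S=X^TX,\qquad R=(\operatorname{diag}S)^{-1/2}\,S\,(\operatorname{diag}S)^{-1/2}.
\]
Their nonzero eigenvalues are denoted by $\widetilde\lambda_1\ge\dots\ge\widetilde\lambda_n$ and $\lambda_1\ge\dots\ge\lambda_n$, respectively.

The Tracy--Widom law entered principal component analysis through the work of Johnstone \cite{John} on Gaussian data. Pillai and Yin proved it for independent entries with subexponential tails, both for $S$ \cite{PYcov} and for $R$ \cite{PYcor}. Symmetric entries were treated by Bao, Pan and Zhou \cite{BPZ}, and for heavy tails see \cite{Li}. In $R$ the normalization couples the entries of each column, and \cite{PYcor} suggested that other ensembles with dependent entries should be within reach.

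Dependence inside a single vector is now well understood. Bao and Xu \cite{BX} treated unconditional log-concave columns. Chen and Lyu \cite{CL}, using the local laws of \cite{FMPW,MM}, need only concentration of quadratic forms. These results require the columns to be independent of one another. When all entries are coupled, two kinds of results are available. Alt, Erd\H os, Kr\"uger and Schr\"oder \cite{AEKS} allow correlations that decay in a metric on the entries, given a bound on the solution of the matrix Dyson equation. Bourgade, Erd\H os and Yau \cite{BEY} treat invariant ensembles, and Figalli and Guionnet \cite{FG} treat weakly coupled invariant matrices. The ensembles (\ref{hess})--(\ref{sym}) need not have independent columns, decaying correlations or rotation invariance.

Let $\chi_1>\chi_2>\cdots$ be the Airy$_1$ point process. It is the joint limit of $l^{2/3}(\mu_i-2)$, where $\mu_1\ge\dots\ge\mu_l$ are the eigenvalues of the $l\times l$ GOE normalized to have limiting support $[-2,2]$. In particular $\chi_1$ has the law $\mathrm{TW}_1$. Our main results are the following.

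\begin{theorem}[Edge universality]\label{main}
Assume (\ref{dim})--(\ref{sym}). There are deterministic numbers $E_N^\pm$ and $\sigma_N^\pm$, bounded between two positive constants, such that for every fixed $j$ each of the vectors
\[
\Bigl(\frac{n^{2/3}(\widetilde\lambda_i-E_N^+)}{\sigma_N^+}\Bigr)_{i\le j},\qquad
\Bigl(\frac{n^{2/3}(E_N^--\widetilde\lambda_{n+1-i})}{\sigma_N^-}\Bigr)_{i\le j}
\]
converges in distribution to $(\chi_i)_{i\le j}$.
\end{theorem}

\begin{theorem}[Effect of standardization]\label{corr}
Under the same assumptions, for every fixed $i$,
\[
n^{2/3+1/200}\bigl(|\lambda_i-\widetilde\lambda_i|+|\lambda_{n+1-i}-\widetilde\lambda_{n+1-i}|\bigr)\to0\quad\text{in probability}.
\]
\end{theorem}

\begin{corollary}
Theorem \ref{main} holds for the correlation matrix, with the same centering and scaling. For both matrices, gap ratios such as $(\lambda_1-\lambda_2)/(\lambda_2-\lambda_3)$ have limit laws that do not depend on $V$.
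\end{corollary}

Thus tests based on gap ratios, of the kind introduced by Onatski \cite{Ona}, can be calibrated on Gaussian data throughout this class. The centering and scaling themselves depend on $V$. The proof also covers real symmetric matrices; see Remark \ref{symm}.

\begin{example}
Let $\phi,\psi$ be smooth even functions with $a\le\phi''\le L$ and $0\le\psi''\le L$. Let $x_i$ be the singular values of $X$, and set
\[
V(X)=\frac1n\sum_{i,j}\phi(\sqrt n\,X_{ij})+\sum_i\psi(x_i).
\]
For $\psi=0$ the entries are independent, and for quadratic $\phi$ the ensemble is invariant. The theorems apply to all the intermediate models, at any coupling strength. The class (\ref{hess})--(\ref{sym}) is also closed under sums of independent matrices with the same group $\Gamma$.
\end{example}

\begin{remark}
Convexity, sign symmetry and transitivity are each needed. Given a unit vector $w$, take independent rows with law $N(0,(I+\vartheta ww^T)/M)$, with $\vartheta$ a large constant. If $w$ is a coordinate vector, only transitivity fails. If $w$ has equal coordinates, only the sign symmetry fails. If $w$ is uniformly random, only the lower bound in (\ref{hess}) fails. In each case $\widetilde\lambda_1$ is an outlier \cite{Paul}. On the other hand, our assumptions exclude discrete and asymmetric entries, so the theorems do not contain those of \cite{PYcov,PYcor}.
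\end{remark}

Section \ref{s2} fixes notation and states the results we quote. Section \ref{s3} describes the argument and states the key estimate, Proposition \ref{key}. In Section \ref{s4} we deduce the theorems from it, and in Section \ref{s5} we prove it.

\section{Preliminaries}\label{s2}

Constants $c,C$ depend only on $\theta,a,L$ unless stated otherwise. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean or Hilbert--Schmidt norm and inner product, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_p$ for the norm in $L^p(\P)$. Divided differences are written $f[y,y']=(f(y)-f(y'))/(y-y')$. If $f$ is Lipschitz on $\R$, then $Y\mapsto f(Y)$ is Lipschitz on symmetric matrices with the same constant. For $f\in C^1$, its derivative multiplies the entries in an eigenbasis of $Y$ by the divided differences of $f$ at the eigenvalues.

\begin{definition}
An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(n^{-D})$ for every $D$. A random variable is \emph{negligible} if its $L^2$ norm is $O(n^{-D})$ for every $D$. We write $Y\prec Z$ if $|Y|\le n^\eps Z$ w.h.p.\ for every $\eps>0$.
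\end{definition}

We use the following standard facts \cite{BGL}. Let $\mu'=e^{-U}$ be a probability measure on a Euclidean space or a compact manifold, with $\mathrm{Ric}+\nabla^2U\ge\kappa>0$. Then $\mu'$ satisfies the Poincar\'e and logarithmic Sobolev inequalities with constant $1/\kappa$, and Lipschitz functions have Gaussian concentration. Moreover, for $p\ge2$ and any probability measure $\mu''$,
\begin{equation}\label{func}
\|f-\E f\|_p\le C_p\kappa^{-1/2}\|\nabla f\|_p,\qquad W_2(\mu'',\mu')^2\le 2\kappa^{-1}\KL(\mu''|\mu').
\end{equation}
Here $W_p$ is the Wasserstein distance and $\KL$ is relative entropy. The law $\mu$ of $X$ has $\kappa=an$. By Caffarelli's theorem \cite{Caf}, we may write $X=T(G)$, where $G$ has independent standard Gaussian entries and the optimal transport map $T$ is $(an)^{-1/2}$-Lipschitz. By uniqueness, $T$ commutes with $\Gamma$.

Write $X=\sum_{i\le n}x_iu_iv_i^T$ with $x_1>\dots>x_n>0$, choosing the sign of each pair $(u_i,v_i)$ at random. Put
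\[
\xi=\nabla V(X).
\]
Both $X$ and $\xi$ are centered Lipschitz functions of $X$. Concentration and a net argument give
\begin{equation}\label{conc}
\P(\|X\|+\|\xi\|>t)\le e^{-cnt^2}\quad(t\ge C),\qquad \max_i|x_i-\E x_i|\le n^{-1/3}\ \text{ w.h.p.}
\end{equation}

\begin{lemma}\label{small}
There is $s_0>0$ such that $\P(x_n\le s)\le s^{cn}$ for all $s\le s_0$.
\end{lemma}

\begin{proof}
By (\ref{hess}), the density $p$ of $X$ satisfies $p(X+Y)+p(X-Y)\ge2p(X)e^{-nL|Y|^2/2}$. Integrating this shows that every $m$-dimensional marginal has density at most $(nL/2\pi)^{m/2}$. Say $M\ge N$. Then $\P(|Xv|\le2s)\le(Cs)^m$ for each unit vector $v$. A net of mesh $s^{1+\theta/2}$ gives
\[
\P(x_n\le s)\le(3s^{-1-\theta/2})^n(Cs)^m+\P(\|X\|>s^{-\theta/2}).
\]
Now use $m\ge(1+\theta)n$ and (\ref{conc}).
\end{proof}

Given $x=(x_i)$, the singular vectors have density proportional to $e^{-nV}$ with respect to the uniform measure. The density $p(x)$ of the singular values satisfies
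\begin{equation}\label{gas}
\partial_i\log p=\sum_{j\ne i}\frac1{x_i-x_j}+n\varrho_i-nb_i,
\end{equation}
where
\[
b_i=\E[u_i^T\xi v_i\mid x],\qquad \varrho_i=\frac1n\Bigl(\sum_{j\ne i}\frac1{x_i+x_j}+\frac{m-n}{x_i}\Bigr).
\]
Note that
\begin{equation}\label{rho}
0\le\varrho_{i+1}-\varrho_i\le Cx_n^{-2}(x_i-x_{i+1}).
\end{equation}
For $i<j$, the matrices $e_{ij}=(u_iv_j^T+u_jv_i^T)/\sqrt2$ are orthonormal. Define
\[
q_{ij}=n\,\E[\langle\xi,e_{ij}\rangle^2\mid x].
\]

\begin{lemma}\label{ward}
Let $F:\R^{M\times N}\to\R^{M\times N}$ be $C^1$ and $F_i=\E[u_i^TF(X)v_i\mid x]$. Then
\begin{equation}\label{wardF}
\frac{F_i-F_j}{x_i-x_j}=\E\bigl[\langle DF\,e_{ij},e_{ij}\rangle-n\langle F,e_{ij}\rangle\langle\xi,e_{ij}\rangle\bigm| x\bigr].
\end{equation}
In particular,
\begin{equation}\label{wardb}
a-q_{ij}\le\frac{b_i-b_j}{x_i-x_j}\le L.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cD$ be the derivative along the rotation with $\cD u_i=u_j$, $\cD u_j=-u_i$, $\cD v_i=v_j$ and $\cD v_j=-v_i$. Then $\cD X=\sqrt2(x_i-x_j)e_{ij}$ and $\cD e_{ij}=\sqrt2(u_jv_j^T-u_iv_i^T)$. The rotation preserves the uniform measure, so
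\begin{equation}\label{ibp}
\E[\cD\psi\mid x]=\sqrt2\,n(x_i-x_j)\,\E[\psi\,\langle\xi,e_{ij}\rangle\mid x].
\end{equation}
Take $\psi=\langle F,e_{ij}\rangle$. For (\ref{wardb}) take $F=\nabla V$.
\end{proof}

We need two results on Gaussian matrices. The first is the Gaussian case of the edge universality theorem in \cite[Section 2]{AEKS}; see also \cite{LS}.

\begin{theorem}[Deformed GOE]\label{deformed}
Let $l\asymp n$, fix $t>0$, and let $a_1\ge\dots\ge a_l$ be deterministic and bounded. Let $W$ be an $l\times l$ GOE matrix with off-diagonal variance $1/n$. Define $\omega>a_1$ and $\sigma$ by
\[
\frac tn\sum_i(\omega-a_i)^{-2}=1,\qquad \sigma^3=\frac{t^3}n\sum_i(\omega-a_i)^{-3}.
\]
Suppose that $\omega-a_1$ is bounded below. Then, for a deterministic $E$, the largest eigenvalues $y_i$ of $\operatorname{diag}(a_i)+\sqrt t\,W$ satisfy $(n^{2/3}(y_i-E)/\sigma)_{i\le j}\to(\chi_i)_{i\le j}$ in distribution, for every fixed $j$.
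\end{theorem}

\begin{lemma}\label{goe}
For the $l\times l$ GOE with $l\asymp n$, we have $\|\mu_1-\mu_p\|_2\le C(p/l)^{2/3}$ for all $p\le l$. For every $\eps>0$, w.h.p.\ $\mu_1-\mu_p\asymp(p/l)^{2/3}$ for all $p\in[l^\eps,l]$.
\end{lemma}

\begin{proof}
The second claim follows from rigidity \cite{EYY}. For the first, $\|(\mu_1-2)_+\|_2\le Cl^{-2/3}$ by \cite{LR}. For the GUE, the number of eigenvalues above $2-s$, $s\le1$, is a sum of independent Bernoulli variables \cite{AGZ} with mean at least $cls^{3/2}-C$ \cite{GT}. It is therefore less than $p$ with probability at most $e^{-cls^{3/2}}$ when $ls^{3/2}\ge Cp$. The GUE spectrum of size $l-1$ consists of every second point in the union of independent GOE spectra of sizes $l-1$ and $l$ \cite{FR}. By interlacing, the corresponding GOE probability is at most the square root of the GUE one. Integrate in $s$, using the tail bound on the norm for $s>1$.
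\end{proof}

\section{Key ideas and proof sketch}\label{s3}

The comparison in \cite{PYcov,PYcor} exchanges independent columns one at a time. Here there is nothing to exchange, and there is no Gaussian model with the same spectrum. We work instead with the law (\ref{gas}), a log-gas in which the $i$th particle feels the force $b_i$.

By (\ref{wardb}), this force is Lipschitz near the edge if the $q_{ij}$ are bounded there. The gaps can then be squeezed between those of two Dyson Brownian motions with different quadratic confinements, and over a short time the confinement does not matter. The coupling by common Brownian motions comes from \cite{BEYY,LY}. Monotonicity of the gaps under it appears in \cite{AH,MV}.

The difficulty is to bound $q_{ij}$. Convexity alone cannot do this, since it allows a spike that is critical for the formation of an outlier. For $k\le n$ define the $k\times k$ matrix
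\[
\Xi_{ij}=\tfrac12(u_i^T\xi v_j+u_j^T\xi v_i),\qquad i,j\le k.
\]
The following statement concerns only macroscopic scales, and it is the heart of the paper.

\begin{proposition}\label{key}
Every subsequence has a further subsequence along which the following hold.
\begin{enumerate}
\item[(i)] In probability, $n^{-1}\sum_i\delta_{x_i}\to\nu$ and $x_1\to x_+=\max\operatorname{supp}\nu$. The measure $\nu$ is deterministic and has no atoms, and $\nu([x_+-t,x_+])\asymp t^{3/2}$ for $0<t\le c$.
\item[(ii)] Fix $\eta\in(0,c]$ and let $k=\lfloor n\,\nu([x_+-\eta/2,x_+])/4\rfloor$. There is a deterministic bounded $b_*$ such that w.h.p.
\[
x_1-x_{2k}\le\eta,\qquad \|\Xi-b_*I\|\le C\eta^{3/4}.
\]
\end{enumerate}
The constants do not depend on $\eta$. The same holds at the lower edge $x_-=\min\operatorname{supp}\nu\ge s_0$, with the indices reversed.
\end{proposition}

Since $k\asymp n\eta^{3/2}$, the curvature of $SO(k)$ beats the potential when the top $k$ singular vectors are rotated. This bounds $q_{ij}$.

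The proof of Proposition \ref{key} has three ingredients.

First, an equivariant Lipschitz matrix function of $X$ has no outliers. The projection onto its outliers would be stable under noise, so it would correlate with a polynomial of bounded degree in $G$. Sign symmetry prevents such a polynomial from being concentrated on a subspace of dimension $o(n)$. The estimate uses flattenings of matrix-valued chaos, as in \cite{HP,BLNH}. For the link between noise stability and low degree see \cite{Chat}. Gaussian representations were used to control the spectra of convex invariant models in \cite{GS}.

Second, a random vector drawn from any equivariant subspace of dimension of order $n$ is, marginally, close to a Gaussian vector. This is in the spirit of Sudakov's theorem on typical marginals \cite{Sud}.

Third, conditioning on a \emph{fixed} vector being an approximate eigenvector preserves log-concavity. So the value of $\xi$ on such a vector is essentially a function of the vector and the eigenvalue, and it increases with the eigenvalue. By the second point, the vector does not matter. Monotonicity gives the square root edge. An entropy bound shows that $\xi$ is nearly constant on the edge eigenspace, up to possible outliers, and the first point excludes those.

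\section{Proof of the main results}\label{s4}

We work along a subsequence given by Proposition \ref{key}. We treat the upper edge. The lower edge is obtained by reflection, which preserves the form of (\ref{rho}) and (\ref{wardb}).

\begin{lemma}\label{qbound}
There is $C_0$, independent of $\eta$, such that for every sufficiently small fixed $\eta$, w.h.p.\ $q_{ij}\le C_0$ for all $i<j\le k$.
\end{lemma}

\begin{proof}
Multiply the frames $(u_1,\dots,u_k)$ and $(v_1,\dots,v_k)$ on the right by the same independent Haar element of $SO(k)$, and call the results $U_0$ and $W_0$. Let $\cF$ be generated by $x$, $U_0$, $W_0$ and the other singular vectors. Given $\cF$, the original frames are $U_0O$ and $W_0O$, where $O\in SO(k)$ has law
\[
\pi(dO)\propto e^{-n\cV(O\Lambda O^T)}dO,\qquad \cV(B)=V\Bigl(U_0BW_0^T+\sum_{i>k}x_iu_iv_i^T\Bigr).
\]
Here $\Lambda=\operatorname{diag}(x_1,\dots,x_k)$ and $B$ is symmetric. We have $\Xi=O^T\nabla\cV(O\Lambda O^T)O$. We work on the $\cF$-measurable event that $x_1-x_k\le\eta$ and $x_1\le C$.

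We first truncate the gradient. Let $\delta=C\eta^{3/4}$ be the bound in Proposition \ref{key}, let $\cV^*$ be the Legendre transform of $\cV$, and set
\[
\cV^\sharp(B)=\max_{\|Z-b_*I\|\le\delta}\bigl(\langle Z,B\rangle-\cV^*(Z)\bigr).
\]
As $\cV^*$ is $L^{-1}$-strongly convex, $\cV^\sharp$ is convex and its gradient is $L$-Lipschitz. This gradient is the maximizing $Z$, and it equals $\nabla\cV(B)$ whenever $\|\nabla\cV(B)-b_*I\|\le\delta$. Define $\pi^\sharp$ and $\Xi^\sharp$ using $\cV^\sharp$ in place of $\cV$.

Let $A$ be antisymmetric, $B=O\Lambda O^T$ and $Z=\nabla\cV^\sharp(B)$. By convexity, the second derivative of $s\mapsto\cV^\sharp(e^{sA}Be^{-sA})$ at $0$ is, in the sense of second differences, at least
\[
\langle Z,[A,[A,B]]\rangle\ge-|[A,Z]|\,|[A,B]|\ge-2\delta\eta|A|^2.
\]
The Ricci curvature of $SO(k)$ is $(k-2)/4$ \cite{AGZ}. Since $k\asymp n\eta^{3/2}$, we have $2n\delta\eta\le k/8$ for small $\eta$. After mollification on the group, the inequalities of Section \ref{s2} thus hold for $\pi^\sharp$ with $\kappa=k/9$.

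The Fisher information of $\pi$ relative to $\pi^\sharp$ is at most $n^2\eta^2\int|\nabla\cV-\nabla\cV^\sharp|^2d\pi$. It is negligible by Proposition \ref{key} and (\ref{conc}). By the logarithmic Sobolev and Pinsker inequalities, the total variation distance between $\pi$ and $\pi^\sharp$ is negligible.

The map $O\mapsto\Xi^\sharp$ is $(2\delta+L\eta)$-Lipschitz. For $i\ne j$, the entry $\Xi^\sharp_{ij}$ has mean zero under $\pi^\sharp$: changing the signs of the $i$th column of $O$ and of a third column preserves $\pi^\sharp$. Hence
\[
\int2(\Xi^\sharp_{ij})^2\,d\pi^\sharp\le9(2\delta+L\eta)^2/k\le C/n.
\]
Since $\langle\xi,e_{ij}\rangle=\sqrt2\,\Xi_{ij}$, we obtain $n\E[\langle\xi,e_{ij}\rangle^2\mid\cF]\le C$ up to a negligible error. Take the conditional expectation given $x$.
\end{proof}

From now on we fix $\eta$ so small that, in addition, $k/(n\eta^2)\ge C_0+1$.

Multiply $X$ on both sides by independent Haar orthogonal matrices. The result has an invariant density $e^{-n\overline V}$, where $\overline V$ is $C^2$ and $|\nabla\overline V(Y)|\le L|Y|$. Consider its stationary Langevin diffusion $dY=\sqrt{2/n}\,dB-\nabla\overline V(Y)\,dt$. By Girsanov's theorem and the corresponding property of matrix Brownian motion \cite{Bru}, its singular values $x_i(t)$ stay distinct and positive. At each time they have the law (\ref{gas}). For $l\le n$, It\^o's formula shows that the top $l$ of them solve
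\[
dx_i=\sqrt{\frac2n}\,dB_i+\Bigl(\frac1n\sum_{j\le l,\,j\ne i}\frac1{x_i-x_j}-f_i\Bigr)dt,\qquad
f_i=b_i-\varrho_i-\frac1n\sum_{j>l}\frac1{x_i-x_j}.
\]
Let $y_1>\dots>y_l$ solve the same equation, with the same Brownian motions and with $f_i$ replaced by $\kappa y_i$ for a constant $\kappa\ge0$. This is Dyson Brownian motion with linear confinement \cite{AGZ}. Put
\[
g_i=x_i-x_{i+1},\qquad z_i=g_i-(y_i-y_{i+1}),\qquad \zeta_i=f_i-f_{i+1}-\kappa g_i.
\]

\begin{lemma}\label{compare}
For almost every $t$,
\begin{equation}\label{l1}
\frac d{dt}\sum_{i<l}(z_i)_\pm\le-\kappa\sum_{i<l}(z_i)_\pm+\sum_{i<l}(\zeta_i)_\mp.
\end{equation}
If $l=k$ and $\kappa\in\{0,1\}$, then $\sum_i(\zeta_i)_-$ is negligible. If $l=n$ and $\kappa=\kappa_1$ is a large enough constant, then $\sum_i(\zeta_i)_+$ is negligible.
\end{lemma}

\begin{proof}
The interaction contributes $n^{-1}\mathcal G_i(g)$ to the drift of $g_i$, where
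\[
\mathcal G_i(g)=\frac2{g_i}-\sum_{j\le l,\ j\ne i,i+1}\frac{g_i}{(x_i-x_j)(x_{i+1}-x_j)}.
\]
This is nondecreasing in every gap other than $g_i$. The sum
\[
\sum_i\mathcal G_i=\sum_{1<j\le l}\frac1{x_1-x_j}+\sum_{j<l}\frac1{x_j-x_l}
\]
is decreasing in every gap. Hence $\dot z=Az-\kappa z-\zeta$, where $A(t)$ has nonnegative off-diagonal entries and nonpositive column sums. Summing over the indices with $\pm z_i>0$ gives (\ref{l1}).

For $l=k$, by (\ref{rho}) and (\ref{wardb}),
\[
\frac{f_i-f_{i+1}}{g_i}\ge-q_{i,i+1}+\frac1n\sum_{j>k}\frac1{(x_i-x_j)(x_{i+1}-x_j)}.
\]
W.h.p.\ this is at least $-C_0+k/(n\eta^2)\ge1$. For $l=n$ the same ratio is at most $L+Cx_n^{-2}$. The exceptional events contribute negligibly, by (\ref{conc}) and Lemma \ref{small}.
\end{proof}

Take $(l,\kappa)=(k,1)$ or $(n,\kappa_1)$. Start $y$ from an independent sample of its stationary law, which is a multiple of the GOE spectrum, and integrate (\ref{l1}) up to time $n$. With Lemma \ref{goe} we obtain
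\begin{equation}\label{gaps}
\|x_1-x_p\|_2\le C(p/n)^{2/3}\quad(p\le k),\qquad x_1-x_p\asymp(p/n)^{2/3}\ \text{ w.h.p.}\quad(n^\eps\le p\le k).
\end{equation}

\begin{lemma}\label{gaplimit}
There is $\sigma\asymp1$ such that $(n^{2/3}g_i)_{i\le j}\to(\sigma(\chi_i-\chi_{i+1}))_{i\le j}$ in distribution, for every fixed $j$.
\end{lemma}

\begin{proof}
Fix $t>0$ and now start from $y_i(0)=x_i(0)$. By Lemma \ref{compare}, up to negligible errors, the gaps of $x(t)$ are at most those of $y(t)$ for $(l,\kappa)=(k,0)$, and at least those of $y(t)$ for $(l,\kappa)=(n,\kappa_1)$. Given $x(0)$, these two vectors $y(t)$ are distributed as the spectra of
\[
\operatorname{diag}(x_i(0))_{i\le k}+\sqrt t\,W,\qquad e^{-\kappa_1t}\bigl(\operatorname{diag}(x_i(0))_{i\le n}+\sqrt{t_1}\,W\bigr),\qquad t_1=\frac{e^{2\kappa_1t}-1}{2\kappa_1}.
\]
Let $\nu^\circ$ be the uppermost part of $\nu$ of mass $\lim k/n$. Put $I_p(s)=\int(x_++s-y)^{-p}\nu(dy)$, and define $I_p^\circ$ using $\nu^\circ$. By Proposition \ref{key}(i), for $p=2,3$ and $s\to0$,
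\[
I_p(s)\asymp s^{3/2-p},\qquad I_p(s)-I_p^\circ(s)=O(1).
\]
So there are $s,s^\circ>0$ with $t_1I_2(s)=1=tI_2^\circ(s^\circ)$, and Theorem \ref{deformed} applies conditionally on $x(0)$. The two families of gaps, multiplied by $n^{2/3}$, converge to the Airy$_1$ gaps multiplied respectively by
\[
\overline\sigma(t)=t\,I_3^\circ(s^\circ)^{1/3},\qquad \underline\sigma(t)=e^{-\kappa_1t}\,t_1\,I_3(s)^{1/3}.
\]
As $t\to0$ we have $s\asymp s^\circ\asymp t^2$ and $I_2(s)/I_2(s^\circ)\to1$. Since $-d\log I_2/d\log s=2sI_3/I_2\ge c$, it follows that $s/s^\circ\to1$. Since $|d\log I_3/d\log s|\le3$, we get $\overline\sigma/\underline\sigma\to1$, and both are of order one.

Choose a sequence $t\to0$ along which both tend to a limit $\sigma$. The law of $x(t)$ does not depend on $t$. So the probabilities $\P(n^{2/3}g_i>s_i\text{ for all }i\le j)$ converge to those of the claimed limit at every continuity point. Tightness follows from (\ref{gaps}).
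\end{proof}

It remains to pass from gaps to positions. Write $\overline x_l=l^{-1}\sum_{i\le l}x_i$, and use the same notation for other sequences.

\begin{lemma}\label{variance}
For $l\le k$ we have $\var\overline x_l\le Cn^{-4/3}l^{-2/3}$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the Laplacian minus $n\,\xi\cdot\nabla$. For $\psi\in C_c^\infty$ and $F=\nab\psi$, Bochner's identity gives
\[
\E(\mathcal L\psi)^2\ge\E|DF|^2+an\,\E|F|^2.
\]
The functions $\mathcal L\psi$ are dense among the centered functions in $L^2(\mu)$ \cite{CFM}. Also $\nabla\overline x_l=l^{-1}\sum_{i\le l}u_iv_i^T$, so $-\E[\overline x_l\,\mathcal L\psi]=\E\overline F_l$ in the notation of Lemma \ref{ward}. It therefore suffices to show that $|\E\overline F_l|\le Cn^{-2/3}l^{-1/3}$ when $\E(\mathcal L\psi)^2\le1$.

Let $\Omega$ be the event in Lemma \ref{qbound}. On $\Omega$, (\ref{wardF}) and the orthonormality of the $e_{ij}$ give
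\[
\mathcal E:=\sum_{i<j\le k}\frac{(F_i-F_j)^2}{(x_i-x_j)^2}\le2\,\E[|DF|^2\mid x]+2C_0n\,\E[|F|^2\mid x].
\]
Thus $\E[\mathbf 1_\Omega\mathcal E]\le C$. For $p<p'\le\min\{2p,k\}$,
\[
|\overline F_p-\overline F_{p'}|=\frac1{pp'}\Bigl|\sum_{i\le p<j\le p'}(F_i-F_j)\Bigr|\le\frac{x_1-x_{p'}}{p'}\sqrt{\mathcal E}.
\]
By (\ref{gaps}), its expectation on $\Omega$ is at most $Cn^{-2/3}p^{-1/3}$. Sum over $p=l,2l,4l,\dots$, and use $\E|\overline F_k|\le k^{-1/2}\|\,|F|\,\|_2\le C/n$. The contribution of $\Omega^c$ is $O(n^{-D})$ for every $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Gaussian data satisfy our assumptions, and their edge limit is $\chi$ \cite{John,Sosh}. So Lemma \ref{variance} and Fatou's lemma give $\var\overline\chi_l\le Cl^{-2/3}$. For general $V$, write
\[
x_i-\E x_1=\bigl[(x_i-\overline x_l)-\E(x_1-\overline x_l)\bigr]+(\overline x_l-\E\overline x_l).
\]
The bracket depends only on finitely many gaps. By Lemma \ref{gaplimit} and (\ref{gaps}), $n^{2/3}$ times the bracket converges, jointly in $i$, to $\sigma(\chi_i-\E\chi_1)-\sigma(\overline\chi_l-\E\overline\chi_l)$. Letting $l\to\infty$ and using Lemma \ref{variance}, we find that
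\[
n^{2/3}(x_i-\E x_1)\to\sigma(\chi_i-\E\chi_1)\quad\text{jointly in distribution}.
\]
Moreover $\sigma_n:=n^{2/3}\E(x_1-x_2)/\E(\chi_1-\chi_2)\to\sigma$. Put $c_n=\E x_1-n^{-2/3}\sigma_n\E\chi_1$. These numbers do not depend on the subsequence, so $n^{2/3}(x_i-c_n)/\sigma_n\to\chi_i$ along the full sequence. As $\widetilde\lambda_i=x_i^2$, we may take $E_N^+=c_n^2$ and $\sigma_N^+=2c_n\sigma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
Let $\Delta=\operatorname{diag}S-I$ and $D_{ij}=v_i^T\Delta v_j$. Concentration and the Poincar\'e inequality give $\|\Delta\|\prec n^{-1/2}$ and $\E|\Delta|^2+\E|\tr\Delta|\le C$.

\emph{Step 1: the entries $D_{ij}$ for $i,j\le k$.} We use $\cF$, $\pi$ and $\pi^\sharp$ from Lemma \ref{qbound}. Bounds of the form $\prec$ pass between $\pi$ and $\pi^\sharp$, because their distance is negligible. Each coordinate of $v_i$ is a centered $1$-Lipschitz function of $O$. So $\|v_i\|_\infty\prec n^{-1/2}$, and likewise $\langle\xi,e_{ij}\rangle\prec n^{-1/2}$.

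Along $O\mapsto Oe^{sA}$, the vectors $v_i$ and the matrix $\Delta$ change at speed at most $C|A|$. As $\Delta$ is diagonal, the gradient of $D_{ij}$ is at most $C(\|\Delta\|+\|v_i\|_\infty)\prec n^{-1/2}$. For $i\ne j$, $D_{ij}$ is centered by the sign change used in Lemma \ref{qbound}. Hence (\ref{func}) yields
\[
D_{ij}\prec n^{-1}\quad(i\ne j),\qquad D_{ii}-\E[D_{ii}\mid\cF]\prec n^{-1}.
\]
The identity (\ref{ibp}) also holds given $\cF$. Apply it to $\psi=D_{ij}$, for which
\[
\cD D_{ij}=D_{jj}-D_{ii}+2(x_i^2-x_j^2)\sum_\alpha v_i(\alpha)^2v_j(\alpha)^2.
\]
This gives
\begin{equation}\label{Dii}
D_{ii}-D_{11}\prec n^{-1}+n^{-1/2}(x_1-x_i).
\end{equation}

\emph{Step 2: the common diagonal value.} Let $t=n^{-0.18}$ and $\varphi(y)=\varphi_0((y-\E x_1^2)/t)$. Here $\varphi_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. By (\ref{gaps}) there is $p\asymp nt^{3/2}$ such that w.h.p.
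\[
3t\le x_1^2-x_p^2\le Ct,\qquad \tr\varphi(S)\asymp p.
\]
Use an eigenbasis $(v_i)$ of $S$, including its kernel. The squared gradient of $\varphi(S)_{\alpha\alpha}$ with respect to $S$ is $\sum_{i,j}\varphi[x_i^2,x_j^2]^2v_i(\alpha)^2v_j(\alpha)^2$. W.h.p.\ only pairs with $\min\{i,j\}\le p$ contribute, so the sum over $\alpha$ is at most $Cp/t^2$. By the Poincar\'e inequality,
\[
\sum_\alpha\var\varphi(S)_{\alpha\alpha}\le Ct^{-1/2}.
\]
By transitivity, $\E\varphi(S)_{\alpha\alpha}\in[0,1]$ does not depend on $\alpha$. Hence $\E|\tr\Delta\varphi(S)|\le Ct^{-1/4}$.

The ratio $\tr\Delta\varphi(S)/\tr\varphi(S)$ is thus $O_\P(n^{-0.685})$, and w.h.p.\ it is an average of the $D_{ii}$ with $i\le p$. By (\ref{Dii}), $\max_{i\le p}|D_{ii}|\le n^{-0.679}$ with probability tending to one.

\emph{Step 3: comparison of quadratic forms.} Let $\mathcal B=((S-x_1^2)^2)^{1/2}+n^{-2/3}I$, with eigenvalues $\mathcal B_i$. Split $y\in\R^N$ as $y'+y''$, where $y'=\sum_{i\le p}y_iv_i$ is the projection on the top $p$ eigenvectors. W.h.p.\ $|y'|^2\le n^{2/3}y^T\mathcal By$ and $|y''|^2\le t^{-1}y^T\mathcal By$. With probability tending to one, the parts of $y^T\Delta y$ are bounded by $y^T\mathcal By$ times the following factors, uniformly in $y$.
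\begin{itemize}
\item The terms involving $y''$ give $\|\Delta\|(t^{-1}+2n^{1/3}t^{-1/2})\le n^{-0.07}$.
\item The diagonal terms in $y'$ give $n^{2/3-0.679}\le n^{-0.012}$.
\item The off-diagonal terms in $y'$ give $\max_{i\ne j}|D_{ij}|\sum_{i\le p}\mathcal B_i^{-1}\prec(p/n)^{1/3}\le n^{-0.08}$, by Cauchy--Schwarz and (\ref{gaps}).
\end{itemize}
Therefore $\pm\Delta\le n^{-0.01}\mathcal B$ with probability tending to one.

The $\lambda_i$ are the min-max values of $y^TSy/y^T(I+\Delta)y$. So $\lambda_i$ lies between the $i$th eigenvalues of the two matrices $S(I\pm n^{-0.01}\mathcal B)^{-1}$. These matrices are increasing functions of $S$, and hence
\[
|\lambda_i-x_i^2|\le Cn^{-0.01}(x_1-x_i+n^{-2/3}).
\]
Now apply (\ref{gaps}). At the lower edge replace $x_1$ by $x_n$. The kernel of $S$ is then at distance at least $s_0^2$ from the edge w.h.p., and is included in $y''$.
\end{proof}

\section{Moment and entropy computations}\label{s5}

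This section proves Proposition \ref{key}. On $\R^{M+N}=\R^M\oplus\R^N$ put
\[
\hX=\begin{pmatrix}0&X\\X^T&0\end{pmatrix},\qquad \hxi=\begin{pmatrix}0&\xi\\\xi^T&0\end{pmatrix},\qquad J=\begin{pmatrix}I&0\\0&-I\end{pmatrix}.
\]
The positive eigenvalues of $\hX$ are the $x_i$, and $\Xi$ is the compression of $\hxi$ to the top $k$ eigenvectors $(u_i,v_i)/\sqrt2$. For a random matrix $F$ on $\R^{M+N}$, write $\tau(F)=n^{-1}\E\tr F$. Let $\tau_1(F)$ and $\tau_2(F)$ be the contributions of the two diagonal blocks.

\begin{definition}
A symmetric matrix function $F(X)$ on $\R^{M+N}$ is \emph{equivariant} if
\[
F(AXB^T)=(A\oplus B)F(X)(A\oplus B)^T\qquad\text{for all }(A,B)\in\Gamma.
\]
It is \emph{admissible} if, in addition, $\|F\|$ and the Lipschitz constant of $F$ for the Hilbert--Schmidt norm are bounded uniformly in $n$.
\end{definition}

Bounded Lipschitz functions of $\hX$ or $\hxi$ are admissible. Admissibility is preserved by sums, by products $FF'F$ and by Lipschitz functional calculus. If $F$ is admissible, then $\E F$ is scalar on each of the two blocks and zero between them. It is therefore determined by $\tau_1(F)$ and $\tau_2(F)$.

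\begin{lemma}\label{fourth}
Let $Y(G)$ be an equivariant symmetric matrix whose entries lie in the $d$th Wiener chaos of $G$. Then $\E\tr Y^4\le C_d\,n^{-1}(\E\tr Y^2)^2$.
\end{lemma}

\begin{proof}
Write $Y_{\alpha\beta}$ as the multiple Wiener integral of a kernel $\cA(\alpha,\beta;e_1,\dots,e_d)$ that is symmetric in the $e_i$. Each $e_i$ is a pair consisting of a row and a column, which we view as two elements of $\{1,\dots,M+N\}$. The tensor $\cA$ is $\Gamma$-invariant, and $\E\tr Y^2=d!\,|\cA|^2$.

For $0\le j\le d$, let $\cA_j$ be $\cA$ regarded as a matrix with row index $(\alpha,e_1,\dots,e_j)$ and column index $(\beta,e_{j+1},\dots,e_d)$. The product formula for multiple integrals \cite[Theorem 2.7.10]{NP} expresses the entries of $Y^2$ through the symmetrized contractions $\cA_j\cA_j^T$. Symmetrization decreases the norm, so
\[
\E\tr Y^4=\E|Y^2|^2\le C_d\sum_{j=0}^d|\cA_j\cA_j^T|^2.
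\]

A row or column index of $\cA_j$ is a list of an \emph{odd} number of elements of $\{1,\dots,M+N\}$. Call the set of elements that occur an odd number of times its parity set. This set is nonempty and has at most $2d+1$ elements. Invariance under sign changes makes an entry of $\cA_j$ vanish unless its two indices have the same parity set. So $\cA_j$ is block diagonal, with one block $\cA_{j,P}$ for each parity set $P$.

Blocks whose parity sets lie in the same orbit of the permutation group have the same norm. By transitivity, the sets in an orbit cover all rows or all columns, so the orbit has at least $n/(2d+1)$ members. Hence $|\cA_{j,P}|^2\le(2d+1)|\cA|^2/n$, and
\[
|\cA_j\cA_j^T|^2\le\sum_P|\cA_{j,P}|^4\le\frac{2d+1}n|\cA|^4.\qedhere
\]
\end{proof}

\begin{lemma}[No outliers]\label{noout}
Let $F$ be admissible, with eigenvalues $\lambda_1(F)\ge\lambda_2(F)\ge\cdots$. For every $\eps>0$ there is $c'>0$ such that w.h.p.\ $\lambda_1(F)-\lambda_{\lceil c'n\rceil}(F)\le\eps$.
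\end{lemma}

\begin{proof}
In this proof constants may depend on $\eps$ and on the admissibility bounds. Let $\gamma_i=\E\lambda_i(F)$. W.h.p.\ $|\lambda_i(F)-\gamma_i|\le n^{-1/3}$ for all $i$. Put
\[
s_i=\frac\eps{14}\Bigl(\frac i{M+N}\Bigr)^{1/4},
\]
and choose $r$ to maximize $\gamma_r+7s_r$. Then $\gamma_1-\gamma_r\le\eps/2$, so it suffices to show that $r\ge cn$. We may assume $2r\le M+N$. For $j\ge2r$, maximality gives
\[
\gamma_r-\gamma_j\ge7(1-2^{-1/4})s_j\ge s_j.
\]
Let $\varphi$ be smooth and nondecreasing, equal to $0$ below $\gamma_r-s_r/2$ and to $1$ above $\gamma_r-s_r/4$, with $\varphi'\le8/s_r$. Put $Y=\varphi(F)$. Since $s_1\gg n^{-1/3}$, w.h.p.\ $\tr Y^2\ge r$ and $Y$ has rank less than $2r$.

On the same event, $|\varphi[\lambda_i(F),\lambda_j(F)]|\le10/s_j$ for all $i,j$. For $j<2r$ this follows from the bound on $\varphi'$. For $j\ge2r$, the divided difference vanishes unless $\lambda_i(F)-\lambda_j(F)\ge s_j/4$. It also vanishes if both indices are at least $2r$. Thus
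\[
\sum_{i,j}\varphi[\lambda_i(F),\lambda_j(F)]^2\le Cr\sum_js_j^{-2}\le Crn.
\]

Now regard $Y$ as a function of $G$ through $X=T(G)$. The map $F\circ T$ is $Cn^{-1/2}$-Lipschitz, so $\E\sum_e|\partial Y/\partial G_e|^2\le Cr$. Let $Y=\sum_dY_d$ be the chaos expansion. Each $Y_d$ is equivariant, and
\[
\sum_d\E|Y_d|^2\ge r/2,\qquad \sum_dd\,\E|Y_d|^2\le Cr.
\]
Hence $\E|Y_d|^2\ge cr$ for some $d\le C$. On the other hand, H\"older's inequality and Lemma \ref{fourth} give
\[
\E|Y_d|^2=\E\tr YY_d\le(\E\tr Y^{4/3})^{3/4}(\E\tr Y_d^4)^{1/4}\le Cr^{3/4}n^{-1/4}(\E|Y_d|^2)^{1/2}.
\]
So $cr\le Cr^{3/2}n^{-1/2}$, that is, $r\ge cn$.
\end{proof}

\begin{lemma}\label{gauss}
Let $\Sigma>0$ be admissible, with $\E\log\det\Sigma\ge-Cn$. Given $X$, let $w$ have law $N(0,\Sigma/n)$. Let $\overline w$ have law $N(0,\E\Sigma/n)$. Then the $W_1$ distance between the laws of $w$ and $\overline w$ tends to zero.
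\end{lemma}

\begin{proof}
Let $f$ be $1$-Lipschitz, and let $f_\eps$ be its convolution with $N(0,\eps^2I/n)$. Then $|f-f_\eps|\le C\eps$. Gaussian integration by parts and Bessel's inequality give $|\nabla^2f_\eps|\le\sqrt n/\eps$ in the Hilbert--Schmidt norm.

Let $\Sigma_t=t\Sigma+(1-t)\E\Sigma$, and let $w_t$ have conditional law $N(0,\Sigma_t/n)$. Then
\[
\frac d{dt}\E f_\eps(w_t)=\frac1{2n}\E\bigl\langle\E[\Sigma\mid w_t]-\E\Sigma,\ \nabla^2f_\eps(w_t)\bigr\rangle.
\]
The mutual information of $X$ and $w_t$ is at most $\E\KL(N(0,\Sigma_t)|N(0,I))\le Cn$. By (\ref{func}), the conditional law of $X$ given $w_t$ is thus at expected $W_2$ distance at most $C$ from $\mu$. As $\Sigma$ is Lipschitz, $\E|\E[\Sigma\mid w_t]-\E\Sigma|\le C$. The distance in the lemma is therefore at most $C\eps+C/(\eps\sqrt n)$, with $C$ depending on the admissibility bounds.
\end{proof}

For $y\in\R$ and $w=(w_1,w_2)\in\R^M\oplus\R^N$, define
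\[
\mu_{y,w}(dX)\propto e^{-\frac n2|(\hX-y)w|^2}\mu(dX),\qquad \phi_y(w)=\int w^T\hxi w\,d\mu_{y,w}.
\]
The added potential is convex, so (\ref{func}) holds for $\mu_{y,w}$ with $\kappa=an$.

\begin{lemma}\label{entropy}
\begin{enumerate}
\item[(a)] We have $\partial_y\phi_y(w)\ge4a|w_1|^2|w_2|^2/(a+|w|^2)$.
\item[(b)] Fix $y\in\R$ and $\eta>0$, and put $K=(\hX-y)^2+\eta^2$. Let $Q\ge0$ be admissible, let $\Sigma=K^{-1}+Q$, and let $\overline w$ have law $N(0,\E\Sigma/n)$. Then, as $n\to\infty$,
\[
|\tau(\hxi\Sigma)-\E\phi_y(\overline w)|\le La^{-1/2}\,\tau(\Sigma)\sqrt{\tau(KQ)}+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\ell(X)=w^T\hX w=2w_1^TXw_2$. Integration by parts in the direction $w_1w_2^T$ gives
\[
\phi_y(w)=4y|w_1|^2|w_2|^2-|w|^2\int\ell\,d\mu_{y,w}.
\]
The derivative in $y$ of the last integral is $n$ times the variance of $\ell$ under $\mu_{y,w}$. The Hessian of the potential of $\mu_{y,w}$ in a direction $Y$, divided by $n$, is at least
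\[
a|Y|^2+|Yw_2|^2+|Y^Tw_1|^2\ge\frac{a+|w|^2}{4|w_1|^2|w_2|^2}\,\ell(Y)^2.
\]
By the Brascamp--Lieb inequality \cite{BGL}, $n\var\ell\le4|w_1|^2|w_2|^2/(a+|w|^2)$. This proves (a).

(b) Let $\mathsf P$ be the joint law of $(X,w)$ from Lemma \ref{gauss}, and let
\[
\mathsf P_*(dX,dw)\propto e^{-\frac n2w^TKw}\mu(dX)\,dw.
\]
Under $\mathsf P_*$, the conditional law of $X$ given $w$ is $\mu_{y,w}$, and that of $w$ given $X$ is $N(0,K^{-1}/n)$. The marginal of $X$ is proportional to $(\det K)^{-1/2}\mu$. The function $\log\det K$ is $C\sqrt n/\eta$-Lipschitz, so by Gaussian concentration the entropy of $\mu$ relative to this marginal is at most $C/\eta^2$. The chain rule gives
\[
\KL(\mathsf P|\mathsf P_*)\le\frac C{\eta^2}+\frac12\E\bigl[\tr KQ-\log\det(I+KQ)\bigr]\le\frac C{\eta^2}+\frac n2\tau(KQ).
\]
Conditioning on $w$ instead, we see that the same bound holds for $\E\KL(\mathsf P(\cdot\mid w)|\mu_{y,w})$.

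The map $X\mapsto w^T\hxi w$ is $L|w|^2$-Lipschitz. Under $\mathsf P$ we have $\E w^T\hxi w=\tau(\hxi\Sigma)$ and $\|\,|w|^2\|_2=\tau(\Sigma)+o(1)$. So (\ref{func}) and Cauchy--Schwarz yield the claim, with $w$ in place of $\overline w$.

To replace $w$ by $\overline w$, we bound the gradient of $\phi_y$. By Jensen's inequality,
\[
\KL(\mu_{y,w}|\mu)\le\frac n2\E|(\hX-y)w|^2\le Cn|w|^2,
\]
where $w$ is now fixed. By (\ref{func}) and (\ref{conc}), $\|X\|$ and $\|\xi\|$ have norm at most $C(1+|w|)$ in $L^2(\mu_{y,w})$. For a unit vector $w'$,
\[
\partial_{w'}\phi_y(w)=2\int w'^T\hxi w\,d\mu_{y,w}-n\operatorname{Cov}_{\mu_{y,w}}\bigl(w^T\hxi w,\ w'^T(\hX-y)^2w\bigr).
\]
By the Poincar\'e inequality this is at most $C(1+|w|)^4$ in absolute value. The norms of the random vectors $w$ and $\overline w$ have Gaussian tails and are bounded w.h.p. So Lemma \ref{gauss} gives $\E\phi_y(w)-\E\phi_y(\overline w)\to0$.
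\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Pass to a subsequence along which $m/n$, $\E x_1$, $\E x_n$ and $n^{-1}\sum_i\delta_{\E x_i}$ converge. Call the last three limits $x_+$, $x_-$ and $\nu$. By (\ref{conc}), the corresponding random quantities converge in probability, and $x_-\ge s_0$ by Lemma \ref{small}.

Apply Lemma \ref{noout} to $\hX$ with its eigenvalues clipped at a large constant $C$. This shows that $x_+=\max\operatorname{supp}\nu$. Apply it also to $-\psi(\hX)$, where $\psi$ is Lipschitz, $\psi(y)=y$ on $[s_0,C]$, and $\psi=C$ outside $(0,C)$. This shows that $x_-=\min\operatorname{supp}\nu$.

\emph{Step 1: the equation for $\nu$.} By (\ref{conc}), along a further subsequence there is a bounded function $h$ such that
\[
\tau(\hxi f(\hX))=\frac1n\E\sum_ib_if(x_i)\to\int hf\,d\nu\qquad\text{for all }f\in C_c(0,\infty).
\]
Let $\varrho(y)=\int(y+y')^{-1}\nu(dy')+(\lim m/n-1)/y$, a smooth decreasing function on $(0,\infty)$. Put $H=2(h-\varrho)$. Integrating by parts in (\ref{gas}) and letting $n\to\infty$ gives
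\[
\int Hf\,d\nu=\iint f[y,y']\,\nu(dy)\nu(dy')
\]
for smooth $f$. With $g(z)=\int(z-y)^{-1}\nu(dy)$ this becomes
\begin{equation}\label{loop}
g(z)^2=\int\frac{H(y)}{z-y}\,\nu(dy).
\end{equation}
In particular $|g(z)|^2\le C/|\Im z|$, so $\nu$ has no atoms.

\emph{Step 2: monotonicity of $h$.} We claim that
\begin{equation}\label{mono}
a\le h[y,y']\le L\qquad\text{for $\nu\otimes\nu$-almost every }(y,y').
\end{equation}
For the upper bound, multiply (\ref{wardb}) by $(x_i-x_j)f_1(x_i)f_2(x_j)$, where $f_1,f_2\ge0$ and the support of $f_1$ lies to the right of that of $f_2$. Then sum over $i,j$ and pass to the limit.

For the lower bound, let $y<y'$ be Lebesgue points of $h$ with respect to $\nu$. Below we let first $n\to\infty$ and then $\eta\to0$. Let $K$ be as in Lemma \ref{entropy}, centered at either point. Since $\nu$ has no atoms, $\eta^2\tau(K^{-1})\to0$. So we can choose $s=s(\eta)\to\infty$ with $\tau(K^{-1})\ll s\ll\eta^{-2}$ for both points.

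Choose a Lipschitz $f\ge0$ supported in $[y-\eta,y+\eta]$ such that $\int hf\,d\nu/\int f\,d\nu\to h(y)$. Put
\[
Q=\Theta f(\hX)\Theta,\qquad \Theta=\vartheta_1I_M\oplus\vartheta_2I_N,
\]
where $\vartheta_1,\vartheta_2>0$ are chosen so that $\Sigma=K^{-1}+Q$ has $\tau_1(\Sigma)=\tau_2(\Sigma)=s/2$. For any function $\varphi$ we have $\tr J\varphi(\hX)=(M-N)\varphi(0)$. Hence $\tau_1(f(\hX))=\tau_2(f(\hX))$ and $|\tau_1(K^{-1})-\tau_2(K^{-1})|\le C$. It follows that
\[
\Theta=\vartheta(I+\eps J),\qquad \eps=O(1/s),\qquad \vartheta^2\tau(f(\hX))=s(1+o(1)).
\]
As $JKJ=(\hX+y)^2+\eta^2$ is bounded on the range of $f(\hX)$, and $\Theta\hxi\Theta=\vartheta_1\vartheta_2\hxi$, we obtain
\[
\tau(KQ)\le Cs(\eta^2+s^{-2})\to0,\qquad \tau(\hxi\Sigma)=s\,(h(y)+o(1)).
\]
Lemma \ref{entropy}(b) now gives $\E\phi_y(\overline w)/s\to h(y)$.

The same construction at $y'$ gives $\E\phi_{y'}(\overline w)/s\to h(y')$, with the \emph{same} law of $\overline w$. Both $|\overline w_1|^2$ and $|\overline w_2|^2$ concentrate at $s/2$. By Lemma \ref{entropy}(a),
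\[
h(y')-h(y)\ge\lim_{s\to\infty}\frac{as}{a+s}\,(y'-y)=a(y'-y).
\]
This proves (\ref{mono}).

\emph{Step 3: the square root edge.} By (\ref{mono}), $H$ has a version on a neighborhood of $[x_-,x_+]$ whose divided differences lie in $[2a,C]$. For real $y$ in this neighborhood, (\ref{loop}) reads
\begin{equation}\label{quad}
\Bigl(g(z)-\frac{H(y)}2\Bigr)^2=\frac{H(y)^2}4-\int\frac{H(y)-H(y')}{z-y'}\,\nu(dy').
\end{equation}
Take $z=y+i\eta$ and let $\eta\to0$. Since $\nu$ has no atoms, the integral converges uniformly to the function $\mathcal R(y)=\int H[y,y']\,\nu(dy')$, which is therefore continuous. So $\nu$ has the continuous density $\pi^{-1}(\mathcal R-H^2/4)_+^{1/2}$. This density vanishes at $x_+$ and is positive at points arbitrarily close to $x_+$. Hence $\mathcal R(x_+)=H(x_+)^2/4$.

Now take $y=x_+$ and $z=x_++t$ with $0<t\le1$ in (\ref{quad}). We get
\[
\Bigl(g(x_++t)-\frac{H(x_+)}2\Bigr)^2=t\int\frac{H[x_+,y']}{x_++t-y'}\,\nu(dy')\asymp t\,g(x_++t).
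\]
Thus $g(x_++t)\asymp1$, $g(x_+)=H(x_+)/2$, and $g(x_+)-g(x_++t)\asymp\sqrt t$. Equivalently,
\[
\int\frac{\nu(dy)}{(x_+-y)(x_+-y+t)}\asymp t^{-1/2}.
\]
The upper estimate gives $\nu([x_+-t,x_+])\le Ct^{3/2}$. Given this, the region $x_+-y\notin[\eps t,t/\eps]$ contributes at most $C\sqrt\eps\,t^{-1/2}$ to the integral. For a small constant $\eps$, the lower estimate then gives $\nu([x_+-t/\eps,x_+])\ge ct^{3/2}$. This proves (i). The argument at $x_-$ is the same.

\emph{Step 4: proof of (ii).} The bound on $x_1-x_{2k}$ follows from (i) and (\ref{conc}). Let $f$ be Lipschitz with values in $[0,1]$, equal to $1$ on $[x_+-\eta,x_++\eta]$ and to $0$ outside $[x_+-2\eta,x_++2\eta]$. We take $2\eta<s_0$. Put
\[
P=f(\hX),\qquad b_*=\tau(\hxi P^2)/\tau(P^2),\qquad F=P(\hxi^{\,\mathrm c}-b_*)P.
\]
Here $\hxi^{\,\mathrm c}$ is $\hxi$ with its eigenvalues clipped at a large constant, so that $\hxi^{\,\mathrm c}=\hxi$ w.h.p. The matrix $F$ is admissible, and $\|\Xi-b_*I\|\le\|F\|$ w.h.p. By concentration, it suffices to show that $\limsup\E\lambda_1(\pm F)\le C\eta^{3/4}$. The two signs are treated alike.

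Suppose that $\E\lambda_1(F)\to t>0$ along a subsequence. Let $\Pi=\varphi(F)$, where $\varphi$ is Lipschitz and nondecreasing, equal to $0$ below $t/4$ and to $1$ above $t/2$. By Lemma \ref{noout}, $\tau(\Pi)$ is bounded away from zero. Put $Q_1=P\Pi P$ and $Q_2=P^2$. Then
\[
\tau((\hxi-b_*)Q_1)=\tau(F\Pi)+o(1)\ge\frac t4\tau(\Pi)+o(1)\ge\frac t4\tau(Q_1)+o(1).
\]
The left side is at most $C\tau(Q_1)+o(1)$, so $\tau(Q_1)$ is also bounded away from zero. By the choice of $b_*$, we have $\tau((\hxi-b_*)Q_2)=0$.

Let $s=\eta^{-1/2}$ and $K=(\hX-x_+)^2+\eta^2$, and set
\[
\Sigma_j=K^{-1}+\frac{s\,Q_j}{\tau(Q_j)},\qquad j=1,2.
\]
These matrices are admissible. By (i), $\tau(\Sigma_j)\le Cs$. The support of $f$ gives $\tau(KQ_j)\le5\eta^2\tau(Q_j)$. Since $J\hX=-\hX J$, we have $PJP=0$, so $\tau_1(Q_j)=\tau_2(Q_j)$. Consequently $\E\Sigma_1=\E\Sigma_2$, and Lemma \ref{entropy}(b) applies to both matrices with the same $\overline w$. Subtracting the two estimates gives
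\[
\frac{st}4-o(1)\le\tau(\hxi\Sigma_1)-\tau(\hxi\Sigma_2)\le Cs\sqrt{s\eta^2}+o(1).
\]
The admissibility bounds enter only the terms $o(1)$. Hence $t\le C\eta^{3/4}$, with $C$ independent of $\eta$. The proof at $x_-$ is identical.
\end{proof}

\begin{remark}\label{symm}
Let $X$ instead be a real symmetric $n\times n$ matrix satisfying (\ref{hess}), with a law invariant under conjugation by all diagonal sign matrices and by a transitive permutation group. Its mean is scalar, and we subtract it. Then Theorem \ref{main} holds for the extreme eigenvalues of $X$, with bounded centerings of either sign, by the same proof with the following simplifications.

Take the $x_i$ to be the eigenvalues, $u_i=v_i$, $\varrho_i=0$, $\hX=X$ and $\hxi=\xi$. Lemma \ref{small} is not needed, and the GOE replaces Gaussian data in the proof of Theorem \ref{main}. In Lemma \ref{fourth}, the $e_i$ are unordered pairs of indices. There is only one block, so $\Theta$ is scalar and $J$ does not appear. In Lemma \ref{entropy}(a), $4|w_1|^2|w_2|^2$ is replaced by $|w|^4$. This case contains both Wigner matrices with smooth, symmetric, uniformly log-concave entries and convex invariant ensembles, subject to the upper bound in (\ref{hess}).
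\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AH} A. Aggarwal and J. Huang. Edge rigidity of Dyson Brownian motion with general initial data. arXiv:2308.04236.
\bibitem{AEKS} J. Alt, L. Erd\H os, T. Kr\"uger and D. Schr\"oder. Correlated random matrices: band rigidity and edge universality. \emph{Ann. Probab.} 48 (2020), 963--1001.
\bibitem{AGZ} G. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge Univ. Press, 2010.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BLNH} A. Bandeira, K. Lucca, P. Nizi\'c-Nikolac and R. van Handel. Matrix chaos inequalities and chaos of combinatorial type. \emph{Proc. STOC} (2025).
\bibitem{BPZ} Z. Bao, G. Pan and W. Zhou. Tracy--Widom law for the extreme eigenvalues of sample correlation matrices. \emph{Electron. J. Probab.} 17 (2012).
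\bibitem{BX} Z. Bao and X. Xu. Extreme eigenvalues of log-concave ensemble. arXiv:2212.11634.
\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332 (2014).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau and J. Yin. Fixed energy universality for generalized Wigner matrices. \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{Bru} M.-F. Bru. Diffusions of perturbed principal component analysis. \emph{J. Multivariate Anal.} 29 (1989).
\bibitem{Caf} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214 (2000).
\bibitem{Chat} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{CL} G. Chen and X. Lyu. Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.} 214 (2004).
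\bibitem{EYY} L. Erd\H os, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229 (2012).
\bibitem{FMPW} Z. Fan, R. Ma, E. Paquette and Z. Wang. Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.
\bibitem{FG} A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. \emph{Acta Math.} 217 (2016).
\bibitem{FR} P. Forrester and E. Rains. Interrelationships between orthogonal, unitary and symplectic matrix ensembles. In \emph{Random Matrix Models and Their Applications}, MSRI Publ. 40, 2001.
\bibitem{GT} F. G\"otze and A. Tikhomirov. The rate of convergence for spectra of GUE and LUE matrix ensembles. \emph{Cent. Eur. J. Math.} 3 (2005).
\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18 (2009).
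\bibitem{HP} U. Haagerup and G. Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} 71 (1993).
\bibitem{John} I. Johnstone. On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} 29 (2001), 295--327.
\bibitem{LY} B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{LR} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).
\bibitem{LS} J. O. Lee and K. Schnelli. Edge universality for deformed Wigner matrices. \emph{Rev. Math. Phys.} 27 (2015).
\bibitem{Li} Y. Li, Z. Lin, Y. Liu, J. Xie and H. Zhao. Staircase phase transitions for the extreme eigenvalues of heavy-tailed sample correlation matrices. arXiv:2610.06731.
\bibitem{MM} R. Ma and T. Misiakiewicz. The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.
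\bibitem{MV} O. Mangoubi and N. Vishnoi. Private covariance approximation and eigenvalue-gap bounds for complex Gaussian perturbations. arXiv:2306.16648.
\bibitem{NP} I. Nourdin and G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge Univ. Press, 2012.
\bibitem{Ona} A. Onatski. Testing hypotheses about the number of factors in large factor models. \emph{Econometrica} 77 (2009).
\bibitem{Paul} D. Paul. Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica} 17 (2007).
\bibitem{PYcor} N. S. Pillai and J. Yin. Edge universality of correlation matrices. \emph{Ann. Statist.} 40 (2012), 1737--1763.
\bibitem{PYcov} N. S. Pillai and J. Yin. Universality of covariance matrices. \emph{Ann. Appl. Probab.} 24 (2014).
\bibitem{Sosh} A. Soshnikov. A note on universality of the distribution of the largest eigenvalues in certain sample covariance matrices. \emph{J. Stat. Phys.} 108 (2002).
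\bibitem{Sud} V. N. Sudakov. Typical distributions of linear functionals in finite-dimensional spaces of high dimension. \emph{Dokl. Akad. Nauk SSSR} 243 (1978).
\end{thebibliography}

\end{document}
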